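\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\title{Robust Ergodicity in Two-way Bootstrap Percolation\\ and Other Monotone Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Color the nodes of $\Z^d$ black and white, update them by a monotone local rule, and let every update go wrong with a small probability. For every $d\ge2$, we determine exactly which rules forget their initial configuration under all sufficiently small positive noise. The criterion involves only the speeds of half-spaces, and it is a counterpart of Toom's stability theorem. In particular, noisy two-way $r$-bootstrap percolation is exponentially ergodic at small noise for all $r$ and $d$. We also prove that the majority model on $\Z^2$ is exponentially ergodic under small biased noise.
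\end{abstract}

\section{Introduction}
Let each node of $\Z^d$ be black or white, and update all nodes simultaneously in rounds. In \emph{two-way $r$-bootstrap percolation} (two-way $r$-BP), a node is black in the next round exactly when at least $r$ of its $2d$ neighbors are black now. Extending a planar result of Schonmann~\cite{Sch90}, Zehmakan~\cite{Z} found that on a torus the outcome passes through three phases as the initial density grows. That paper asks what can be said about monotone rules in general. It also contrasts the case $r=d$, where ties go to black, with the \emph{majority model}, where a tied node keeps its color.

Such rules are meant to describe voters, magnets and processors, all of which make mistakes. The basic question is therefore: Does any trace of the initial configuration survive if every node errs with a small probability in every round? If none does, the process is called \emph{ergodic}.

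The main general result is due to Toom~\cite{Toom}; see~\cite{Gacs24} for a survey and~\cite{SST} for extensions. It says that a constant configuration is stable under small noise if and only if the rule erases finite islands of the other color. Thus a rule that erases islands of both colors remembers one bit forever. This leaves the ergodicity of all other rules undecided, and continuous-time examples show that the answer is delicate. Suppose that a birth needs a pair of black neighbors, so that black rectangles cannot grow. If the pair must be north and east, Durrett and Gray~\cite{DG,BG} found two invariant measures under suitable noise. If all pairs are allowed, Chen~\cite{Chen92,Chen94} showed that spontaneous births destabilize the white state.

Ergodicity at small noise has been proved for special families. These include one-dimensional monotone nearest-neighbor rules~\cite{Gray}, nilpotent and permutive rules and rules with a spreading symbol~\cite{MST}, and processes that preserve a product measure~\cite{MT}. The planar majority model is expected to be ergodic when the noise favors one color, since large islands of that color should then grow~\cite{Gacs24}. We are not aware of a proof. See~\cite{BBJW} for the unbiased model on a fixed torus.

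We give a classification for all monotone rules. Write $1$ for black and $0$ for white. A \emph{rule} $F$ consists of a finite set $N\subset\Z^d$ and a monotone function $f:\{0,1\}^N\to\{0,1\}$, and it acts by $F\xi(x)=f((\xi(x+y))_{y\in N})$. A set $S\subseteq N$ is \emph{$b$-forcing} if $f=1$ whenever $S$ is black, and \emph{$w$-forcing} if $f=0$ whenever $S$ is white. The \emph{speed} of a non-constant rule in direction $u\in\R^d$ is
\[
s(u):=\max_{S\ b\text{-forcing}}\ \min_{y\in S}\ u\cdot y .
\]
If the black set is $\{x:u\cdot x\ge c\}$, then one round later it is $\{x:u\cdot x\ge c-s(u)\}$. We call $F$
\begin{itemize}
\item \emph{invasive} if, for some $v\in\R^d$, either $s(u)>v\cdot u$ for a dense set of $u$, or $s(u)<v\cdot u$ for a dense set of $u$;
\item \emph{balanced} if $s$ is linear.
\end{itemize}
A balanced rule is never invasive.

A \emph{probabilistic automaton} is a function $\varphi:\{0,1\}^{N'}\to[0,1]$ with $N'$ finite. In each round, each node independently becomes black with the probability that $\varphi$ assigns to its neighborhood. The automaton is \emph{positive} if $0<\varphi<1$. It is an \emph{$\varepsilon$-perturbation} of $F$ if $N'\supseteq N$ and $|\varphi-f|\le\varepsilon$; it need not be monotone. The simplest perturbation, $F_{\alpha,\beta}$, has $\varphi=\alpha$ where $f=0$ and $\varphi=1-\beta$ where $f=1$. An automaton is \emph{exponentially ergodic} if there are a measure $\pi$ and constants $C,c>0$ such that, from every initial configuration, the law at time $t$ on every finite set $S$ is within $C|S|e^{-ct}$ of $\pi$ in total variation.

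\begin{theorem}\label{main}
Let $F$ be a non-constant monotone rule on $\Z^d$.
\begin{itemize}
\item[(a)] If $F$ is invasive, then for every finite $N'\supseteq N$ there is $\varepsilon>0$ such that every positive $\varepsilon$-perturbation with neighborhood $N'$ is exponentially ergodic.
\item[(b)] If $F$ is neither invasive nor balanced, then there are arbitrarily small $\alpha,\beta>0$ for which $F_{\alpha,\beta}$ has at least two invariant measures.
\item[(c)] If $F$ is balanced and $d\ge2$, then there is a finite $N'$ such that, for every $\varepsilon>0$, some positive $\varepsilon$-perturbation with neighborhood $N'$ has at least two invariant measures.
\end{itemize}
Hence, for $d\ge2$, all sufficiently small positive perturbations of $F$ are ergodic if and only if $F$ is invasive.
\end{theorem}

\begin{corollary}\label{threshold}
Let $N=-N$, and let a node become black exactly when at least $r$ nodes of its neighborhood are black, where $1\le r\le|N|$ and $2r\ne|N|+1$. Then the conclusion of Theorem~\ref{main}(a) holds. This covers two-way $r$-BP for all $d$ and all $1\le r\le2d$.
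\end{corollary}

The excluded threshold is the exact majority, which is balanced. Our method also applies to its best-known instance.

\begin{theorem}\label{majority}
Let $F$ be the majority of a node of $\Z^2$ and its four neighbors. There is $\varepsilon_0>0$ such that $F_{\alpha,\beta}$ is exponentially ergodic whenever $0<\alpha+\beta\le\varepsilon_0$ and $|\alpha-\beta|\ge(\alpha+\beta)^{8/7}$.
\end{theorem}

In particular, every fixed ratio $\alpha/\beta\ne1$ gives ergodicity at small noise.

Section~\ref{defs} collects preliminaries and Section~\ref{ideas} explains the approach. Theorem~\ref{main} is proved in Section~\ref{class} and Theorem~\ref{majority} in Section~\ref{maj}.

\subsection{Definitions and Preliminaries}\label{defs}
We write $\|\cdot\|$ for the maximum norm, which we use for distances unless stated otherwise, and $|\cdot|$ for the Euclidean norm. Elements of $\Z^d\times\Z$ are called \emph{points}. The \emph{parents} of $(x,t)$ are the points $(x+y,t-1)$ with $y\in N$. An \emph{$R$-path} is a sequence of points at consecutive times whose spatial steps have norm at most $R$. A set of points is \emph{$R$-connected} if any two of its points are joined within it by steps of norm at most $R$. A quantity is \emph{negligible} in $n$ if it is $O(n^{-c})$ for every $c$.

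A set is $b$-forcing if and only if it meets every $w$-forcing set. The speed is continuous, and $\R^d$ is a union of finitely many polyhedral cones on each of which $s(u)=u\cdot y$ for a fixed $y\in N$. Exchanging the colors replaces $s(u)$ by $-s(-u)$. Put
\[
\Sigma^-:=\{v:v\cdot u\le s(u)\ \forall u\},\qquad \Sigma^+:=\{v:v\cdot u\ge s(u)\ \forall u\}.
\]
These are the intersections of the convex hulls of all $w$-forcing sets and of all $b$-forcing sets, respectively. The following is the only external result that we use.

\begin{theorem}[Toom~\cite{Toom}]\label{toom}
Let $F$ be a non-constant rule with $\Sigma^+=\emptyset$. There is $\varepsilon>0$ with the following property. Let $D$ be a random set of points with $\Pr[S\subseteq D]\le\varepsilon^{|S|}$ for all finite $S$. If $\xi_0$ is fully black and $\xi_t(x)\ge F\xi_{t-1}(x)$ whenever $(x,t)\notin D$, then $\Pr[\xi_t(x)=0]\le1/3$ for all $x,t$.
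\end{theorem}

A vector $u$ is \emph{generic} for $N$ if $u\cdot y\ne0$ for all $y\in N\setminus\{0\}$. A rule is \emph{advancing} if $\{y\in N:u\cdot y>0\}$ is $b$-forcing for every generic $u$. The constant black rule is advancing. As a first observation, a walk along white parents can be made either to run or to stay in a bounded set.

\begin{lemma}\label{zonotope}
Consider an advancing rule and a generic vector $u^*$. Let $Y:=\{y\in N\cup-N:u^*\cdot y>0\}$ and $P:=\{\sum_{y\in Y}t_yy:0\le t_y\le2\}$. Every $w$-forcing set $S$ meets $Y$, and for every $x\in P$ it contains some $y$ with $x+y\in P$.
\end{lemma}
\begin{proof}
The set $S$ meets every generic open half-space. Hence it meets $Y$, and $\sum_{y\in S}\lambda_yy=0$ for some probability vector $\lambda$. Among the representations of $x$, take one that minimizes $\sum(t_y-1)^2$. Suppose that $x+y\notin P$ for all $y\in S$. Then $0\notin S$, $t_y>1$ for $y\in S\cap Y$, and $t_{-y}<1$ for $y\in S\setminus Y$. For small $\eta>0$, move each of these coefficients toward $1$ by $\eta\lambda_y$. This preserves $x$ and contradicts minimality.
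\end{proof}

\subsection{Proof Techniques and Some Insights}\label{ideas}
\textbf{The difficulty.} In a suitable moving frame, an invasive rule lets one color, say black, advance in all generic directions. In the remaining directions it may stand still, as it does along the axes in two-way $r$-BP with $2\le r\le d$. There black can gain ground only through errors in its favor, which we call \emph{births}. Births may be arbitrarily rarer than the opposite errors, called \emph{deaths}. We therefore cannot afford to lose any speed to deaths.

\textbf{Proof techniques.} We first sort the deaths into isolated clusters of increasing size. This sparsity technique is due to G\'acs~\cite{Gacs86}; see also~\cite{DRS}. We then show that deaths never push a half-space back, by comparing the two walks of Lemma~\ref{zonotope}. The polytope $P$ is related to the droplets built from quasi-stable directions in~\cite{BSU}.

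The layer next to a black half-space evolves by an advancing rule of lower dimension. This allows an induction on the dimension, an idea used for bootstrap percolation by Schonmann~\cite{Sch92}. The induction shows that white points eventually do not percolate in space-time, which implies ergodicity.

For the converse, we find directions that sum to zero, such that a half-space gains ground at random times in one of them and loses none in the others. A block argument in the spirit of Bramson and Gray~\cite{BG} then reduces the claim to Theorem~\ref{toom}.

\textbf{Tie-breaking rule.} Theorem~\ref{main} gives the contrast between the two tie-breaking rules a precise form. Giving ties to black makes the rule invasive, so no small positive noise can leave any memory. Keeping the current color makes it balanced, so the outcome can depend on the details of the noise.

\section{The Classification}\label{class}
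An \emph{$(\varepsilon,\rho)$-noise} is a pair of independent, translation-invariant random sets of points, $D$ (deaths) and $B$ (births), with two properties.
\begin{itemize}
\item Each point lies in $D$ with probability at most $\varepsilon$, and the restrictions of $D$ to sets at distance more than $\rho$ are independent.
\item The time slices of $B$ are independent, and every finite subset of a slice is contained in $B$ with positive probability.
\end{itemize}
Let $G$ be a rule and $D'$ a set of points. A \emph{$(G,D')$-trajectory} on $[t_0,t_1]$ is a sequence of configurations such that, for $t_0<t\le t_1$,
\[
\xi_t(x)=1\quad\text{if }(x,t)\in B,\text{ or if }G\xi_{t-1}(x)=1\text{ and }(x,t)\notin D'.
\]
There is a smallest such trajectory, and it starts fully white. Our first goal is the following statement, in which $\varepsilon$ does not depend on the births.

\begin{proposition}\label{prop}
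Let $R,\rho\ge1$ and let $G$ be advancing with $N\subseteq[-R,R]^d$. There is $\varepsilon>0$ such that the following holds for every $(\varepsilon,\rho)$-noise. Let $W$ consist of the deaths and the white points of the smallest $(G,D)$-trajectory on $[0,\infty)$. The probability that a given point at time $n$ lies in an $R$-connected subset of $W$ of diameter at least $n/2$ is negligible in $n$.
\end{proposition}

\subsection{Deaths Are Sparse}
For a large $L_0$ let $L_{k+1}:=L_k^{3/2}$. Put $E_0:=D$ and
\[
E_{k+1}:=\{z\in E_k:\ L_k<\|z-z'\|\le L_{k+1}/4\text{ for some }z'\in E_k\}.
\]
The set $I_k:=E_k\setminus E_{k+1}$ splits into \emph{clusters} of diameter at most $L_k$, at mutual distance more than $L_{k+1}/4$. For $A\ge1$, let $D_A^K$ be the set of points that are within distance $AL_k$ of $I_k$ for some $k<K$. Let $D_A:=\bigcup_KD_A^K$. The next lemma is proved in the appendix, Section~\ref{app sparse}.

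\begin{lemma}\label{sparse}
Given $R,\rho,A_{\max}\ge1$ and $\delta>0$, there are $L_0>10R$ and $\varepsilon>0$ such that, for every $(\varepsilon,\rho)$-noise and all $1\le A\le A_{\max}$, the following hold.
\begin{itemize}
\item[(i)] The $AL_k$-neighborhoods of distinct clusters of $I_k$ are at distance at least $L_{k+1}/5$.
\item[(ii)] An $R$-path with $n$ steps has at most $\delta(n+L_K)$ points in $D_A^K$.
\item[(iii)] Whether $z\in D_A^K$ depends only on the deaths within distance $L_K$ of $z$. The probability that $z\in D_A\setminus D_A^K$ is negligible in $L_K$. Almost surely $D\subseteq D_A$.
\item[(iv)] The probability that a given point lies in an $R$-connected subset of $D_A$ of diameter at least $n$ is negligible in $n$.
\end{itemize}
\end{lemma}

Since $L_0\ge R$, the parents of a point outside $D^K_{A+1}$ lie outside $D^K_A$. The same holds for $D_{A+1}$ and $D_A$.

\subsection{Half-spaces Do Not Retreat}
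\begin{lemma}\label{retreat}
Let $G$ be advancing with $N\subseteq[-R,R]^d$. There are $\delta_G>0$ and $C=C_G\ge1$, depending only on $G$ and $R$, with the following property. Suppose that Lemma~\ref{sparse} has been applied with $\delta\le\delta_G$ and $A_{\max}\ge CA+1$. Let $\xi$ be a $(G,D_A)$-trajectory on $[t_0,t]$, and let $(x,t)\notin D_{CA}$ be white. Then, for every $u\in\R^d$, there is a path of successive white parents from $(x,t)$ to time $t_0$ that stays in $H:=\{x':u\cdot x'\ge u\cdot x\}$.
\end{lemma}
\begin{proof}
Choose a generic $u^*$ such that $u^*\cdot y>0$ implies $u\cdot y\ge0$ for $y\in N\cup-N$. A small perturbation of $u$ has this property. Let $Y$ and $P$ be as in Lemma~\ref{zonotope}, so that $H+P\subseteq H$ and $Y\subseteq P$. Only the signs of $u^*\cdot y$ matter, so we may take $u^*$ from a fixed finite list, scaled so that $u^*\cdot y\ge1$ on $Y$. Let $C_0\ge1$ bound $|u^*\cdot y|$ for $y\in P\cup[-R,R]^d$, over the whole list. Set $\delta_G:=1/(8C_0)$ and $C:=19RC_0$.

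Define a process $\zeta^K$ as follows. It is always white outside $H$, and it is black on $H$ at time $t_0$. At later points of $H$ it is white on $D_A^K$ and follows $G$ elsewhere. We prove by induction on $K$ that
\begin{equation}\label{eq:claim}
\text{every white point of $\zeta^K$ in $H$ lies in $D^K_{CA}$.}
\end{equation}
For $K=0$ the set $H$ stays black, because $Y\cap N$ is $b$-forcing.

Assume~\eqref{eq:claim} for $K$. A \emph{defect} is a point that is black in $\zeta^K$ and white in $\zeta^{K+1}$. A \emph{source} is a point within distance $AL_K$ of $I_K$. It suffices to show that every defect is within distance $CAL_K$ of $I_K$, and we do so by induction on its time.

At a defect that is not a source, both processes follow $G$, so one of its parents is a defect. Suppose that it is also \emph{clean}, meaning outside $D^K_{CA+1}$. Then its parents in $H$ are black in $\zeta^K$ by~\eqref{eq:claim}. Its white parents in $\zeta^{K+1}$ form a translate of a $w$-forcing set, and those that lie in $H$ are defects.

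Let $z$ be a defect that is not a source. We follow two paths of defects backward from $z$, each until it first meets a source. Both end, since there are no defects at time $t_0$. At unclean points they move to any parent that is a defect. At clean points they use Lemma~\ref{zonotope}.
\begin{itemize}
\item The \emph{runner} takes a step in $Y$.
\item The \emph{stayer} remains in $a+P$. The anchor $a\in H$ is initially the position of $z$, and it is reset to the current position after each step from an unclean point.
\end{itemize}
By the induction on time, all points of both paths other than $z$ are within distance $CAL_K$ of $I_K$. They form a $2R$-connected set, so by Lemma~\ref{sparse}(i) they are near a single cluster. Hence the two endpoints are at distance at most $\ell:=3AL_K$.

If the runner takes $n$ steps, then the stayer takes at most $n+\ell$. By Lemma~\ref{sparse}(ii), each path has at most $m:=\delta_G(n+2\ell)$ unclean points. The scalar product with $u^*$ increases by at least $n-m-C_0m$ along the runner, and by at most $C_0(2m+1)$ along the stayer. Comparing the endpoints gives
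\[
n\le m+C_0(3m+1+\ell)\le4C_0m+2C_0\ell=\tfrac12(n+2\ell)+2C_0\ell .
\]
Thus $n\le6C_0\ell$, and $z$ is within distance $Rn+AL_K\le CAL_K$ of $I_K$. This proves~\eqref{eq:claim}.

Let $\zeta:=\lim_K\zeta^K$. The point $(x,t)$ is black in $\zeta$ and white in $\xi$. Any such point after time $t_0$ lies outside $D_A$, so it has a parent of the same kind. All such points are in $H$, and they give the required path.
\end{proof}

\subsection{Half-spaces Advance}
Let $G$ be advancing, and let $V$ be the real span of $N$. For $u\in V\setminus\{0\}$ put
\[
g(u):=\min\{|u\cdot y|:y\in N,\ u\cdot y\ne0\}.
\]
Define the \emph{layer rule} $G_u$ on $N\cap u^\perp$ by fixing the inputs with $u\cdot y>0$ to be black and those with $u\cdot y<0$ to be white. There are finitely many layer rules, and their neighborhoods span proper subspaces of $V$. Each is advancing: given $u'$ generic for $N\cap u^\perp$, apply the definition for $G$ to $u+\eta u'$ with $\eta>0$ small.

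The gap $g(u)$ can be tiny. The next lemma, proved in Section~\ref{app directions}, lets us round $u$ to a direction with a usable gap.

\begin{lemma}\label{directions}
For all large $M$ and every unit vector $u\in V$, there is $u'\in V\setminus\{0\}$ with $g(u')\ge M^{-2|N|-3}$ and $|u-u'|\le g(u')/M$.
\end{lemma}

Define $A^*(G,A):=A$ if $V=\{0\}$, and otherwise
\[
A^*(G,A):=\max_uA^*(G_u,C_GA+1).
\]
Starting from the rule of Proposition~\ref{prop} and $A=1$, this recursion involves finitely many pairs $(G,A)$, none of which depends on $L_0$. We now fix $L_0$ and $\varepsilon$ by Lemma~\ref{sparse}, using the smallest $\delta_G$ and the largest $A^*$ that occur.

For such a pair, call $z=(x,t)$ an \emph{$n$-failure} if $z\notin D_{A^*(G,A)}$ and some $(G,D_A)$-trajectory on $[t-n,t]$ is white at $z$.

\begin{lemma}\label{failure}
For each of these pairs, the probability that a given point is an $n$-failure is negligible in $n$.
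\end{lemma}
\begin{proof}
We use induction on $\dim V$. If $V=\{0\}$, then $G$ is constantly black and there are no failures. Let $\dim V\ge1$, and write $C=C_G$ and $A^*=A^*(G,A)$.

Call $z=(x,t)$ \emph{$\tau$-good} if it is not a $\tau$-failure for any pair $(G_u,CA+1)$, and no $R$-connected subset of $D_{A^*}$ of diameter at least $\tau$ comes within distance $R\tau$ of $z$. This event depends only on $D$ and the births in $(t-\tau,t]$. By the induction hypothesis and Lemma~\ref{sparse}(iv), it fails with probability negligible in $\tau$.

\medskip\noindent\emph{Step 1: gaining one layer.}
Let $\xi$ be a $(G,D_A)$-trajectory on $[t-2\tau,t]$. Let $z=(x,t)\notin D_{A^*}$ be white and $\tau$-good, and let $u\in V\setminus\{0\}$. We claim that there is a white point $(x'',t'')\notin D_{A^*}$ with
\begin{equation}\label{eq:near}
t-2\tau\le t''<t,\qquad x''\in x+V,\qquad\|x''-x\|\le2R\tau,
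\end{equation}
and $u\cdot(x''-x)\ge g(u)$.

Let $\Lambda$ be the set of points $(x',t')$ with $x'\in x+V$, $t-\tau\le t'\le t$ and $\|x'-x\|\le R(t-t')$. Suppose that all white points of $\Lambda$ with $u\cdot(x'-x)\ge g(u)$ lie in $D_{CA}$. Consider a point of $\Lambda\setminus D_{CA+1}$ with $u\cdot x'=u\cdot x$ and $t'>t-\tau$. Its parents with $u\cdot y>0$ are black, so $\xi$ is black there whenever $G_u$ prescribes black.

By induction on time, $\xi$ therefore dominates the smallest $(G_u,D_{CA+1})$-trajectory on $[t-\tau,t]$ at all points of $\Lambda$ with $u\cdot x'=u\cdot x$. That trajectory is black at $z$, since $z\notin D_{A^*}$ and $z$ is $\tau$-good. This is a contradiction.

So $\Lambda\setminus D_{CA}$ contains a white point with $u\cdot(x'-x)\ge g(u)$, necessarily before time $t$. Follow the path of Lemma~\ref{retreat} from it for $\tau$ steps. As $z$ is $\tau$-good, the path has a point outside $D_{A^*}$. This proves the claim.

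Now let $u\in V$ be a unit vector. Apply the claim to the vector $u'$ given by Lemma~\ref{directions} with $M=4\sqrt d\,R\tau$. For a constant $a$ and all large $\tau$, we obtain~\eqref{eq:near} together with
\begin{equation}\label{eq:gain}
u\cdot(x''-x)\ge g(u')-2\sqrt d\,R\tau\,|u-u'|\ge g(u')/2\ge\tau^{-a}.
\end{equation}

\medskip\noindent\emph{Step 2: a seed grows.}
Put $\tau_j:=\lfloor j^{1/(2a+6)}\rfloor$. Let $\mathcal C_j(t_0)$ be the event that all points $(x,t_0+j)$ with $|x|^2\le j$ are $\tau_j$-good. It fails with probability negligible in $j$. Fix a large $T$ such that these probabilities sum to at most $1/2$ over $j>T$. Let $\mathcal S(t_0)$ be the event that all points $(x,t_0)$ with $\|x\|\le2RT$ are births.

Assume $\mathcal S(t_0)$ and $\mathcal C_j(t_0)$ for $T<j\le J$, and consider a $(G,D_A)$-trajectory that starts before $t_0$. We claim that for $0\le j\le J$ it has no white point $(x,t_0+j)\notin D_{A^*}$ with $x\in V$ and $|x|^2\le\max(j,T)$.

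For $j\le T$, Lemma~\ref{retreat} would give a white path that ends at a birth. Now take a counterexample with $j>T$ minimal. Apply Step~1 with $\tau=\tau_j$ and $u=-x/|x|$, or with any unit $u\in V$ if $x=0$. By~\eqref{eq:near} and~\eqref{eq:gain},
\[
|x''|^2\le|x|^2-2|x|\tau^{-a}+4dR^2\tau^2 .
\]
If $|x|\ge\sqrt j/2$, this is at most $j-\tau^3+4dR^2\tau^2$. Otherwise it is at most $j/4+4dR^2\tau^2$. Both bounds are at most $j-2\tau\le t''-t_0$ when $T$ is large. Thus $(x'',t'')$ is an earlier counterexample, which proves the claim.

\medskip\noindent\emph{Step 3: many attempts.}
By translation invariance it suffices to consider the point $(0,0)$. Let $t_i:=-\lceil n/2\rceil-i\lceil\sqrt n\rceil$ for $1\le i\le\sqrt n/4$, so that $t_i>-n$ for large $n$. Define
\[
\mathcal A_i:=\mathcal S(t_i)\cap\bigcap_{T<j\le n^{1/4}}\mathcal C_j(t_i).
\]
The events $\mathcal C_j(t_i)$ depend only on $D$ and on births after time $t_i$. Hence $\Pr[\mathcal A_i]\ge\Pr[\mathcal S(0)]/2$, which is a positive constant.

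Let $K$ be maximal with $L_K\le n^{1/4}$. Define $\mathcal A_i'$ like $\mathcal A_i$, but with every set $D_{A'}$ replaced by $D^K_{A'}$. Both events inspect these sets only within distance $O(n^{1/4})$ of $(0,t_i)$. By Lemma~\ref{sparse}(iii), they differ with negligible probability, and the events $\mathcal A_i'$ are independent for large $n$.

Thus, outside an event of negligible probability, some $\mathcal A_i$ holds, and so does $\mathcal C_j(t_i)$ for all $i$ and all $n^{1/4}<j\le n$. By Step~2, $(0,0)$ is then not an $n$-failure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
A set as in the statement has an $R$-connected subset through the given point that has diameter at least $n/4$ and lies within distance $n/4+R$ of that point. Since $D\subseteq D_1$, each point of this subset lies in $D_{A^*(G,1)}$ or is an $\lfloor n/2\rfloor$-failure for $(G,1)$, provided $n$ is large. Apply Lemma~\ref{failure}, a union bound and Lemma~\ref{sparse}(iv).
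\end{proof}

\subsection{Invasive Rules}
We pass from white paths to ergodicity by tracking undetermined points, as in~\cite{BMM}, and by the squaring argument of Martinelli and Olivieri~\cite{MO}.

\begin{lemma}\label{ergodic}
Let $\varphi\ge\varphi'$ be probabilistic automata with neighborhood in $[-r,r]^d$, where $r\ge1$ and $\varphi'$ is monotone. Let $\zeta$ be the $\varphi'$-process started fully white. Suppose that the probability of a white $r$-path in $\zeta$ from $(0,t)$ to time $0$ is negligible in $t$. Then $\varphi$ is exponentially ergodic.
\end{lemma}
\begin{proof}
Give each point an independent uniform variable, and make it black when this variable is below the transition probability. This couples the $\varphi$-processes from all initial configurations, and each of them dominates $\zeta$.

Call a point \emph{undetermined} if its color depends on the initial configuration. Such a point is white in $\zeta$, and unless its time is $0$ it has an undetermined parent. So the probability $\psi(t)$ that $(0,t)$ is undetermined is negligible. It is also non-increasing.

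If $(0,2t)$ is undetermined, then so is some $(x,t)$ with $\|x\|\le rt$, and $(0,2t)$ is undetermined for the process started at time $t$. These two events are independent, so $\psi(2t)\le(3rt)^d\psi(t)^2$. Hence $\chi(t):=(6rt)^d\psi(t)$ satisfies $\chi(2t)\le\chi(t)^2$. Since $\chi(t)<1/2$ for some $t$, the function $\psi$ decays exponentially. Finally, an invariant measure exists by compactness, and the law at time $t$ on $S$ is within $|S|\psi(t)$ of it.
\end{proof}

On a torus of side $L>2rt$, a node is undetermined at time $t$ with probability at most $\psi(t)$. Each of our ergodicity results therefore also gives mixing time $O(\log L)$ on the torus.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
After exchanging the colors if necessary, $s(u)>v_0\cdot u$ on a dense set. Then $v_0$ lies in the rational polytope $\Sigma^-$. Let $v$ be a rational point in the relative interior of $\Sigma^-$. We can write $v=\lambda v_0+(1-\lambda)v_1$ with $0<\lambda\le1$ and $v_1\in\Sigma^-$. Hence $s(u)>v\cdot u$ on a dense set too.

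Choose $m\ge1$ with $mv\in\Z^d$, and define $G\xi(x):=F^m\xi(x-mv)$. The speed of $G$ is $m(s(u)-v\cdot u)$. Whether this is positive depends only on the signs of $u\cdot y$ for $y$ in the neighborhood of $G$. It is therefore positive for every generic $u$, so $G$ is advancing.

Let $\varphi$ be a positive $\varepsilon$-perturbation with $N'\subseteq[-r,r]^d$, and let $\alpha:=\min(\min\varphi,1/2)$. Take independent births and deaths with probabilities $\alpha$ and $2\varepsilon$ at each point. The smallest trajectory $\zeta$ of $F$ with these births and deaths is the process of a monotone automaton $\varphi'\le\varphi$.

Put $\zeta'_n(x):=\zeta_{mn}(x-nmv)$. Let $(x,n)\in B$ if $(x-nmv,mn)$ is a birth. Let $(x,n)\in D$ if there is a death within spatial distance $mr$ of $x-nmv$ in the rounds $m(n-1)+1,\dots,mn$. This is an $(O(\varepsilon),O(1))$-noise, with constants that depend only on $F$ and $r$, and $\zeta'$ is a $(G,D)$-trajectory.

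A white $r$-path of $\zeta$ from $(0,t)$ to time $0$ yields a white $R$-path of $\zeta'$, where $R:=m(r+\|v\|)$. This path runs from one of boundedly many points at time $\lfloor t/m\rfloor$ to time $0$. Proposition~\ref{prop} and Lemma~\ref{ergodic} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{threshold}]
Every generic open half-space contains exactly $m:=|N\setminus\{0\}|/2$ elements of $N$. If $r\le m$, then $s(u)>0$ for generic $u$. Otherwise $2r\ne|N|+1$ gives $|N|-r+1\le m$, and the same argument applies to white.
\end{proof}

\subsection{All Other Rules}
\begin{lemma}\label{stable}
Let $F_0,F_1$ be rules with neighborhood $N'=[-r,r]^d\cap\Z^d$, $r\ge1$, and let $0<\theta<1$. Suppose that $u_0+\dots+u_k=0$, where $u_0$ is generic, and that
\begin{itemize}
\item each set $\{y\in N':u_i\cdot y\ge0\}$ is $b$-forcing for both rules;
\item the set $\{y\in N':u_0\cdot y>0\}$ is $b$-forcing for $F_1$.
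\end{itemize}
Let each point independently use $F_1$ with probability $\theta$ and $F_0$ otherwise. In addition, let each point independently be a fault with probability $\eta$, in which case its color is arbitrary. If $\eta$ is small enough, then for some $T$ the process started fully black satisfies $\Pr[\xi_{nT}(x)=0]\le1/3$ for all $n,x$.
\end{lemma}
\begin{proof}
Suppose that $(x,T)$ is white and that there are no faults in its past. For each $i$ we can follow white parents to time $0$ using steps with $u_i\cdot y\ge0$. For $i=0$, every non-zero step gains at least $g:=\min\{u_0\cdot y:y\in N',\,u_0\cdot y>0\}$, and zero steps are needed only at points that use $F_0$.

Call a path with $T$ steps in $N'$ \emph{slow} if it has at most $\gamma T$ non-zero steps and takes zero steps only at points that use $F_0$. For a small constant $0<\gamma<1$, some $c>0$ and large $T$, a slow path from $(x,T)$ exists with probability at most
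\[
\sum_{j\le\gamma T}\binom Tj|N'|^j(1-\theta)^{T-j}\le e^{-cT}.
\]

Put $\sigma_0:=\gamma gM-\|u_0\|_1$ and $\sigma_i:=-\|u_i\|_1$ for $i\ge1$, where the integer $M$ is chosen so that $\sum\sigma_i>0$. Let $G$ be the rule that gives black exactly when one of the non-empty sets
\[
\{y\in\Z^d:\|y\|\le rM+1,\ u_i\cdot y\ge\sigma_i\},\qquad 0\le i\le k,
\]
is black. Its speeds in the directions $u_i$ have a positive sum. Since $\sum u_i=0$, it has $\Sigma^+=\emptyset$.

Let $T=M\ell$. Call $(b,n)$ black if the block $\ell b+[0,\ell)^d$ is black at time $nT$. Let $(b,n)\in D$ if a slow path starts in this block at time $nT$, or if a fault occurs within distance $rT$ of the block in the rounds $(n-1)T+1,\dots,nT$. Outside $D$, the block process is black whenever $G$ prescribes black.

The dependence range of $D$ does not depend on $\ell$. Its density tends to $0$ if we first take $\ell$ large and then $\eta$ small. Every finite set contains a fixed fraction of points that are mutually independent, so Theorem~\ref{toom} applies.
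\end{proof}

For a monotone automaton, the laws from the two constant configurations converge to invariant measures. It thus suffices to keep each color at density at least $2/3$ along a sequence of times. Composing an automaton with a lattice shift does not change these laws. Such a shift subtracts a linear function from $s$.

\begin{proof}[Proof of Theorem~\ref{main}(b)]
If $\Sigma^-$ and $\Sigma^+$ were both non-empty, $s$ would be linear. After exchanging the colors we may assume $\Sigma^+=\emptyset$. By Theorem~\ref{toom}, black then persists for all small $\alpha,\beta$. If also $\Sigma^-=\emptyset$, so does white, and we are done.

Otherwise let $v\in\Sigma^-$. As $F$ is not invasive, $s(u)=v\cdot u$ on a non-empty open set. On a smaller open set $s(u)=y\cdot u$ for a fixed $y\in N$, so $v=y$. The convex set $\Sigma^-$ is therefore a single lattice point, and after a shift $\Sigma^-=\{0\}$. Now $s\ge0$, and the cone $Z:=\{u:s(u)=0\}$ has non-empty interior.

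We claim that $Z$ positively spans $\R^d$. If not, some $v'\ne0$ has $v'\cdot u\le0$ on $Z$. Take finitely many generators for each of the cones on which $s$ is linear. Each generator $u$ has $s(u)>0$ or $v'\cdot u\le0$. Hence $\eta v'\in\Sigma^-$ for small $\eta>0$, a contradiction.

Choose $u_0\in Z$ generic for a box containing $N$, and choose $u_1,\dots,u_k\in Z$ with $\sum_{i=0}^ku_i=0$. The speed of white in each direction $-u_i$ is zero, so $\{y:-u_i\cdot y\ge0\}$ is $w$-forcing. Apply Lemma~\ref{stable} to the directions $-u_i$, with the colors exchanged, $F_0=F$, $F_1$ constantly white, and faults that produce black. For any small $\theta$ and all sufficiently small $\eta$, white persists in the resulting automaton $F_{\eta,(1-\eta)\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Here $s(u)=y\cdot u$ for some $y\in N$, so after a shift $s=0$. Every set $\{y\in N:u\cdot y\ge0\}$ is then forcing for both colors. Take a box $N'\supseteq N$ as in Lemma~\ref{stable}, a generic $u_0$, and $Y:=\{y\in N':u_0\cdot y>0\}$. Let $F_0:=F$. Let $F_1$ adopt the color of $x+Y$ if that set is monochromatic, and follow $F$ otherwise. This rule is monotone.

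Since $d\ge2$, the set $Y$ contains linearly independent vectors $y_1,y_2$. Choose $u$ with $u\cdot y_1>u_0\cdot y_1$ and $-u\cdot y_2>u_0\cdot y_2$. Put $u_1:=(u-u_0)/2$ and $u_2:=(-u-u_0)/2$. Then $u_0+u_1+u_2=0$. Each set $\{y\in N':u_i\cdot y\ge0\}$ meets $Y$, so it is forcing for both colors under $F_1$ as well.

Lemma~\ref{stable} now applies to both colors. Take $\theta\le\varepsilon/2$ and a small $0<\eta\le\varepsilon/2$, and let faults pick a uniformly random color.
\end{proof}

\section{The Majority Model}\label{maj}
The majority rule is not advancing. We show that biased noise makes it advancing on large blocks.

By symmetry assume $\alpha>\beta$. Put $\varepsilon:=\alpha+\beta$, $h:=\varepsilon^{1/7}$ and $q:=\sqrt{1+h/2}$. Then $\alpha\ge\varepsilon(1+h)/2$ and $\beta\le\varepsilon(1-h)/2$. Let $\zeta$ be the following process, started fully white. Independently at each point, an \emph{error} sets the color to white with probability $\varepsilon/2$ and to black with probability $q^2\varepsilon/2$. Otherwise the majority rule is applied. On top of this, independent \emph{extra births} make a point black with a tiny positive probability. If that probability is small enough, $\zeta$ is the process of a monotone automaton below $F_{\alpha,\beta}$.

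Let $\ell:=2\lceil h^{-1}\log^2(1/h)\rceil$ and $T:=\lceil\ell^2/\varepsilon\rceil$. Let $Q:=[-\ell,8\ell]^2\cap\Z^2$, and let $Q^+$ be the set of nodes within distance $1$ of $Q$. Write $Q(k)$ for the set of nodes of $Q$ at $\|\cdot\|_1$-distance at least $k$ from all four corners. The next lemma is proved in Section~\ref{app block}.

\begin{lemma}\label{block}
There is an event, determined by the errors in $Q^+\times\{1,\dots,T\}$, whose probability tends to $1$ as $\varepsilon\to0$ and on which the following holds. If $Q(3\ell)$ is black at time $0$, then $Q(\ell/2)$ is black at time $T$, and $Q(4\ell)$ is black in at least one of any two consecutive rounds of $[0,T]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{majority}]
Let $O:=\{x\in\Z^2:\|x\|\le\ell,\ \|x\|_1\le3\ell/2\}$ and $J:=\{0,\dots,7\}^2\setminus\{0\}$. Then
\begin{equation}\label{eq:cover}
O\subseteq Q(\ell/2)\qquad\text{and}\qquad Q(3\ell)\subseteq\bigcup_{b\in J}(\ell b+O).
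\end{equation}
For the second inclusion, round $x/\ell$ to a nearest $b\in\{0,\dots,7\}^2$, rounding ties up. Both coordinates of $x-\ell b$ are at most $\ell$ in absolute value. Since $x$ is far from the corners, one of them is at most $\ell/2$ in absolute value, and $b\ne0$.

Let $G$ give black exactly when one of the four reflections of $J$ in the coordinate axes is black. Every generic open half-plane contains one of them, so $G$ is advancing.

Call $(b,n)$ black if $\ell b+O$ is black in $\zeta$ at time $nT$. Let $(b,n)\in B$ if all nodes of this set receive extra births at time $nT$. Let $(b,n)\in D$ if, during the rounds $(n-1)T+1,\dots,nT$, the event of Lemma~\ref{block} fails for one of the four reflections of $Q$, translated by $\ell b$. By~\eqref{eq:cover}, the block process is a $(G,D)$-trajectory. The dependence range of $D$ is at most $20$, and its density tends to $0$ with $\varepsilon$. So for small $\varepsilon_0$, Proposition~\ref{prop} applies with $R=15$.

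Consider a white $1$-path of $\zeta$ from $(0,t)$ to time $0$. For its step between times $j$ and $j+1$, let $n:=\lfloor j/T\rfloor$. Choose $b$ so that the center of $\ell b+Q$ is nearest to the position at time $j$. Both ends of the step lie in $\ell b+Q(4\ell)$. By Lemma~\ref{block} and~\eqref{eq:cover}, either $(b,n+1)\in D$ or some point of $(b+J)\times\{n\}$ is white. In both cases $(b,n)$ is within distance $7$ of the set $W$ of Proposition~\ref{prop}.

Consecutive steps give pairs $(b,n)$ at distance at most $1$. Hence $W$ contains a $15$-connected set that joins a bounded neighborhood of $(0,\lfloor t/T\rfloor)$ to time $0$ or $1$. This has negligible probability in $t$, and Lemma~\ref{ergodic} finishes the proof.
\end{proof}

\section{Future Work}
For every rule that is not balanced, Theorem~\ref{main} decides whether $F_{\alpha,\beta}$ is ergodic for all small $\alpha,\beta>0$. For balanced rules, our non-ergodic perturbation is not of this simple form. In particular, we do not settle whether the planar majority model with small \emph{unbiased} noise has two invariant measures. Theorem~\ref{majority} only confines possible non-ergodicity to the cusp $|\alpha-\beta|<(\alpha+\beta)^{8/7}$. Is the model ergodic whenever $\alpha\ne\beta$?

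It would also be interesting to extend Theorem~\ref{majority} to $d\ge3$. Proposition~\ref{prop} holds in every dimension, but our proof of Lemma~\ref{block} rests on a planar identity.

\appendix
\section{Appendix}
\subsection{Proof of Lemma~\ref{sparse}}\label{app sparse}
Throughout, $L_0$ is large in terms of the given constants. Part (i) holds because $L_{k+1}/4-2AL_k\ge L_{k+1}/5$.

For (ii), consider the times at which the path is within distance $AL_k$ of $I_k$. By (i), two such times differ by at most $3AL_k$ or by at least $L_{k+1}/(5R)$. There are thus at most $4AL_k(1+5Rn/L_{k+1})$ of them. Summing over $k<K$ gives at most
\[
4A\sum_{k<K}L_k+20ARn\sum_{k\ge0}L_k^{-1/2}\le\delta(L_K+n).
\]

For (iii), the event $z\in E_k$ depends only on the deaths within distance $\sum_{1\le j\le k}L_j/4\le L_k/3$ of $z$. This gives the locality of $D_A^K$, since $AL_{K-1}+L_K/3\le L_K$. It also shows that the events $z\in E_k$ and $z'\in E_k$ are independent when $\|z-z'\|>L_k$. So $p_k:=\Pr[z\in E_k]$ satisfies $p_{k+1}\le L_{k+1}^{d+1}p_k^2$, that is,
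\[
L_{k+1}^{3(d+1)}p_{k+1}\le\bigl(L_k^{3(d+1)}p_k\bigr)^2 .
\]
With $\varepsilon:=e^{-1}L_0^{-3(d+1)}$ we get $p_k\le\exp(-2^k)$. Since $\log L_k=(3/2)^k\log L_0$, the sum $\sum_{k\ge K}(2AL_k+1)^{d+1}p_k$ is negligible in $L_K$. It bounds $\Pr[z\in D_A\setminus D^K_A]$. Also $\bigcap_kE_k=\emptyset$ almost surely, so $D=\bigcup_kI_k\subseteq D_A$.

For (iv), we first show that every $R$-connected subset of $D_A^{K+1}$ has diameter at most $4AL_K$. For $K=0$ this follows from (i). For $K\ge1$, the induction hypothesis and (i) show that the subset meets the $AL_K$-neighborhood of at most one cluster of $I_K$. Its diameter is therefore at most $3AL_K+2(4AL_{K-1}+R)\le4AL_K$.

Now let $K$ be maximal with $L_K<n/4$. On the event in (iv), $D_A$ contains an $R$-connected set of diameter at least $n/2$ within distance $n$ of the given point. This set must meet $D_A\setminus D_A^K$. By (iii) and a union bound, this has negligible probability.\qed

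\subsection{Proof of Lemma~\ref{directions}}\label{app directions}
For some $1\le j\le|N|+1$, the interval $(M^{-2j-2},M^{-2j}]$ contains none of the numbers $|u\cdot y|$, $y\in N$. Let $U$ be the span of those $y\in N$ with $|u\cdot y|\le M^{-2j-2}$. Obtain $u'$ from $u$ by subtracting its orthogonal projection onto $U$.

Since $N$ has finitely many subsets, $|u-u'|\le cM^{-2j-2}$ for a constant $c=c(N)$. In particular $u'\ne0$ for large $M$. We have $u'\cdot y=0$ for $y\in U$, and $|u'\cdot y|\ge M^{-2j}/2$ for $y\in N\setminus U$. Hence $g(u')\ge M^{-2j}/2$, and both claims follow for large $M$.\qed

\subsection{Proof of Lemma~\ref{block}}\label{app block}
At each corner of $Q$, use coordinates $(i,j)$ with $i,j\ge0$ that point into $Q$. A \emph{diagram} is a finite set of such cells that is closed under decreasing either coordinate. A \emph{shape} is a configuration whose black set is $Q$ minus one diagram at each corner, where all cells of the diagrams satisfy $i+j\le4\ell$.

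\textbf{The effect of one error.} In a shape, every node has at least two neighbors of its own color. Thus shapes are fixed by the majority rule. Call a node \emph{marginal} if it has exactly two such neighbors. The black marginal nodes are the cells that can be added to a diagram, and the white marginal nodes are the cells that can be removed from one.

Suppose that a single error changes the color of a node $y$, and that the next round has no error. That round produces the old shape, except that the marginal nodes of the old color of $y$ that equal or neighbor $y$ are flipped. Hence each marginal node is flipped by an error at any of exactly three nodes of $Q^+$, namely itself and its two neighbors of the same color.

Define a chain of shapes $X_t$ whose initial black set is $Q(3\ell)$. If round $t$ has exactly one error in $Q^+$, perform the flips just described. Otherwise do nothing. Stop the chain as soon as some diagram has a cell with $i+j=4\ell$. Before that, in each round, each addable cell is added with probability
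\[
\kappa:=\tfrac32\varepsilon\bigl(1-(1+q^2)\varepsilon/2\bigr)^{|Q^+|-1}=(\tfrac32+o(1))\varepsilon,
\]
and each removable cell is removed with probability $q^2\kappa$.

\textbf{A linear drift.} For a diagram $\lambda$ put $\Phi:=\sum_{(i,j)\in\lambda}q^{i+j}$. This is a form of G\"artner's transform for the exclusion process~\cite{Gar}. Extend the indicator $1_\lambda$ by zero to negative coordinates. Then
\[
(q-1)^2\Phi=\sum_{i,j\ge0}q^{i+j}\bigl(1_\lambda(i,j)-1_\lambda(i-1,j)-1_\lambda(i,j-1)+1_\lambda(i-1,j-1)\bigr).
\]
The bracket is a sum of three terms: $+1$ if $(i,j)=(0,0)$, $-1$ if $(i,j)$ is addable, and $+1$ if $(i-1,j-1)$ is removable. Therefore
\[
\sum_{\text{addable}}q^{i+j}-q^2\sum_{\text{removable}}q^{i+j}=1-(q-1)^2\Phi .
\]
So, until the chain stops, $\Phi$ has conditional drift $\kappa(1-(q-1)^2\Phi)$ at each corner. Initially $\Phi_0\le9\ell^2q^{3\ell}$.

We have $q-1\sim h/4$ and $\ell\log q\sim\frac12\log^2(1/h)$. Thus $q^\ell$ exceeds every fixed power of $1/h$ as $\varepsilon\to0$. The drift is at most $\kappa$, so by Markov's inequality the chain stops by time $T$ with probability at most
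\[
4q^{-4\ell}(\Phi_0+\kappa T)=o(1).
\]
Moreover $\kappa(q-1)^2T$ is of order $\log^4(1/h)$, while $\log\Phi_0=O(\log^2(1/h))$. Hence
\[
\mathbb E[\Phi_T;\text{ not stopped}]\le\bigl(1-\kappa(q-1)^2\bigr)^T\Phi_0+(q-1)^{-2}=O(h^{-2}).
\]
The probability that the chain has not stopped and that some diagram of $X_T$ has a cell with $i+j\ge\ell/2$ is therefore $O(h^{-2}q^{-\ell/2})=o(1)$.

\textbf{Comparison with the process.} The probability that $Q^+$ has two errors in equal or consecutive rounds, or an error in round $T$, is
\[
O(T\ell^4\varepsilon^2+\ell^2\varepsilon)=O(\ell^6\varepsilon)=O\bigl(h\log^{12}(1/h)\bigr)=o(1).
\]
Let the event of the lemma be that none of these three unlikely events occurs. Run the majority rule from $X_0$, using only the errors in $Q^+$. On our event, this process is always white outside $Q^+$, and it equals $X_t$ in every round $t$ without an error in $Q^+$. By monotonicity, it is dominated by any process that starts with $Q(3\ell)$ black and uses all errors and extra births. Every $X_t$ is black on $Q(4\ell)$, and $X_T$ is black on $Q(\ell/2)$. This proves both assertions.\qed

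\end{document}
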